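\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\MM}{\mathcal M}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\cF}{\mathcal F}
\newcommand{\nc}{\mathbb C}
\newcommand{\nz}{\mathbb Z}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}

\begin{document}
\addtocounter{section}{-1}

\title[Rigidity of the $3$-spin theory]{Holomorphic Forms on Moduli of Curves and the Rigidity of the $3$-Spin Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study holomorphic $p$-forms on $\M_g$ with coefficients in an arbitrary unitary local system on $\MM_g$. We prove that in the range $1\le p\le (2g-4)/5$ a nonzero form can exist only when $p=(g-1)/3$, the degree of the $3$-spin virtual class. In that degree the irreducible local system is unique, it has rank $3^g$, and the form is unique up to a scalar. In particular, the Hodge numbers $h^{p,0}$ of all finite covers of $\MM_g$ have a gap, of length proportional to $g$, above the $3$-spin degree.
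\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that the $3$-spin theory is singled out by the geometry of one moduli space of curves, without any field theory axioms. Recall that for unpointed curves of genus $g$ the $r$-spin virtual class \cite{W,JKV1} has complex degree
\begin{equation}\label{eq:D}
D=\frac{r-2}{r}\,(g-1).
\end{equation}
Jarvis, Kimura and Vaintrob \cite{JKV} couple this class to the Gromov-Witten theory of a variety, and they point out that it behaves like the Gromov-Witten class of a target of fractional dimension. Here that dimension is $1-2/r$.

In physics these are the only possible dimensions below one, because they form the discrete series of unitary $N=2$ superconformal models \cite{BFK}. The virtual class of such a model is expected to be the Hermitian square of a holomorphic $D$-form with values in a unitary local system of conformal blocks. This leads to a question about $\M_g$ alone. Suppose that some unitary local system carries a nonzero holomorphic $p$-form with $0<p<g-1$. Must $p$ be one of the numbers \eqref{eq:D}, and is the local system then prescribed? We answer both questions in a range that extends past the first of these numbers.

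\begin{thm}\label{thm:main}
Let $1\le p\le(2g-4)/5$. Let $U$ be an irreducible unitary local system on $\MM_g$, and let $\phi$ be a nonzero $U$-valued holomorphic $p$-form which is regular on $\M_g$. Then
\begin{enumerate}
\item $g=3p+1$;
\item $U$ is the local system $W_g$ of rank $3^g$ specified in Definition~\ref{df:W};
\item $\phi$ is unique up to a scalar.
\end{enumerate}
On the locus of rational curves with $g$ fixed elliptic tails attached at $t_1,\dots,t_g$, the form $\phi$, viewed as an alternating product of quadratic differentials, is a nonzero constant multiple of
\begin{equation}\label{eq:flag}
\prod_{i<j}(t_i-t_j)^{1/3}\ \frac{\prod_{a<b}(x_a-x_b)^3}{\prod_{a,i}(x_a-t_i)}\ dx_1^2\cdots dx_p^2 .
\end{equation}
\end{thm}

Thus there are no such forms at all for $(g-1)/3<p\le(2g-4)/5$. The expression \eqref{eq:flag} is a free boson correlator of the first $N=2$ minimal model, which is the model underlying the $3$-spin theory.

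The theorem is a vanishing and uniqueness statement. We do not construct the form in degree $(g-1)/3$. Our range also stops short of the $4$-spin degree $(g-1)/2$, so the question above remains open for larger $p$.

\medskip

The closest analog concerns Siegel modular varieties, whose holomorphic forms occur only in a sparse set of degrees \cite{We}. The proof there rests on the real symplectic group, which has no counterpart for $\MM_g$. For $\MM_g$, earlier vanishing theorems treat special local systems, such as those on which the Torelli group acts trivially \cite{Hain,Pu} or nilpotently \cite{EH}. For $p=1$ and finite monodromy the problem is closely related to Ivanov's question on virtual first Betti numbers; see \cite{PW}. The main work in this paper concerns degrees $p\ge(g-1)/3$.

The proof uses theorems of Harer \cite{Ha} and Looijenga \cite{Lo}, and it borrows three ideas. The first order obstruction in Lemma~\ref{lm:first} is of the kind that Keel \cite{Ke2} used to show that the cotangent line bundle is not semiample. The equation in Lemma~\ref{lm:cardy} is the level two null vector equation of \cite{BPZ} in the case used by Cardy \cite{Ca}; here it comes from the absence of modular forms of weight two. The count in Lemma~\ref{lm:tree} is analogous to secondary homological stability \cite{GKR}, whose slopes $2/3$ and $4/5$ are twice ours.

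\medskip

The paper is organized as follows. The first section collects facts about restricting forms to the boundary. The second derives constraints from the normal directions to the boundary. The third characterizes $W_g$ and studies the forms with values in it. In the fourth we find $W_4$ on a subcurve, and in the fifth we propagate it to the whole curve. The last section treats finite covers.

\section{Preliminaries}

Throughout, a \emph{local system} on $\MM_{h,n}$ is a finite dimensional unitary representation of the pure mapping class group $\Gamma_{h,n}$. We write $T_\gamma$ for a Dehn twist, $\Delta_0$ for the nonseparating boundary divisor, and $\zeta=e^{2\pi i/3}$.

\subsection{Regular forms}

Near a boundary point with smoothing parameters $q_i$, a local system $U$ splits into joint eigenspaces of the twists. A $U$-valued holomorphic form on $\MM_{h,n}$ is \emph{regular} if each eigencomponent is $\prod q_i^{\alpha_i}$ times a logarithmic form, where $0\le\alpha_i<1$, and has no residue along $q_i=0$ when $\alpha_i=0$. We call $e^{2\pi i\alpha_i}$ its monodromy. The space of regular $p$-forms is denoted by $\cF^p_{h,n}(U)$. From now on all forms are regular.

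By the Hodge theory of unitary local systems \cite{Ti}, such forms are closed and inject into $H^p(\MM_{h,n},U)$. In particular, a form of degree zero is an invariant vector.

The \emph{restriction} of a form to a boundary stratum is the pullback of its twist invariant part. It is again regular. The \emph{values} of a form are the vectors in $U$ obtained by evaluating it on Teichm\"uller space. The values of a restriction lie in the span of the values of the original form.

A form $\phi$ has a class in $H^p(\M_{h,n},j_*U)$, where $j$ is the inclusion of $\MM_{h,n}$. Its product with its conjugate is a class in $H^{2p}(\M_{h,n})$. We evaluate this class on $p$-dimensional products of strata and of fibers of forgetful maps, and call the result the \emph{mass} of $\phi$. With the usual normalization it is the squared $L^2$ norm of the restriction. So the mass is nonnegative, depends only on the homology class, and is zero exactly when the restriction is zero.

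Cotangent vectors to $\MM_{h,n}$ are quadratic differentials with at most simple poles at the marked points. We therefore also write a $p$-form as an alternating function $\phi(x_1,\dots,x_p)$ which is such a differential in each $x_a$.

\subsection{Slices}

A boundary stratum is covered by a product of moduli spaces, one for each component of the curve. Decompose the twist invariants of $U$ into irreducible representations of the product of the mapping class groups. The restriction of $\phi$ then becomes a sum of exterior products of forms. When we speak of a restriction, we always fix the degree on each component.

\begin{df}
A \emph{slice} of $\phi$ is a nonzero form on one factor, with irreducible coefficients, obtained from a restriction of $\phi$ by projecting to an isotypic part and applying a linear functional to the other factors and the multiplicity space. The open stratum is allowed.

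A \emph{tail} is a component of genus one which has one special point and carries degree zero.
\end{df}

We use two simple facts without comment. First, if a further degeneration of one component is nonzero on a slice, it is nonzero on the restriction from which the slice was taken. Second, suppose that a connected subcurve carries degree zero in a nonzero restriction. Then the restriction comes from one that is constant on the moduli space of that subcurve. Hence the subcurve may be smoothed, or degenerated in any other way, and the restriction stays nonzero.

\begin{lm}\label{lm:bdry}
Let $0\ne\phi\in\cF^p_{h,n}(U)$.
\begin{enumerate}
\item If $\phi$ restricts to zero on every boundary divisor, then $p=n-3$ when $h=0$, and $p\ge 2h-2+n$ when $h\ge1$.
\item If $h,n\ge1$ and $\phi$ restricts to zero on every separating boundary divisor, then $p\ge h-2+n$.
\item If $p<h$, then $\phi$ has nonzero restriction to $\Delta_0$.
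\end{enumerate}
\end{lm}

\begin{proof}
Let $D'$ be the union of the divisors on which $\phi$ is assumed to vanish, and $D''$ the rest of the boundary. Then $\phi$ is a closed section of the logarithmic de Rham complex with exponents in $(0,1]$ along $D'$. So its nonzero class in $H^p(\MM_{h,n},U)$ lifts to $H^p(\M_{h,n}\setminus D'',j_!U)$.

In (1) this group is $H^p_c(\MM_{h,n},U)$. By \cite{Ha}, the virtual cohomological dimension of $\Gamma_{h,n}$ is $n-3$ for $h=0$ and at most $4h-4+n$ otherwise. Poincar\'e duality gives (1).

For (2), let $h\ge2$ and push forward to the space $\MM_h^{ct}$ of curves of compact type. The compactly supported cohomology of the space of $n$ distinct points on a curve vanishes below degree $n-1$, for any local coefficients. The complex of separating curves of a closed surface of genus $h$ is $(h-3)$-connected \cite{Lo}. Hence $H^k(\MM_h^{ct},j_!L)=0$ for $k\le h-2$ and every representation $L$ of $\Gamma_h$, because this group is the equivariant cohomology of Teichm\"uller space relative to the separating part of its boundary. The Leray spectral sequence gives $p\ge(h-1)+(n-1)$. For $h=1$, use the map to $\MM_{1,1}$, whose fibers are affine of dimension $n-1$.

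For (3), suppose that $\phi$ vanishes on $\Delta_0$, and take a deepest stratum with nonzero restriction. It is of compact type, and by (1) the degree on each component is at least its genus. Thus $p\ge h$.
\end{proof}

\section{Constraints from the Normal Directions}

\subsection{The first order obstruction}

\begin{df}
Let $F\in\cF^k_{h,n}(U)$ and let $z$ be a marked point. A \emph{companion} of $F$ at $z$ is a $U$-valued $k$-form $R(\xi)$ which depends pointwise on the $2$-jet of a local coordinate $\xi$ at $z$, is regular for each local holomorphic choice of $\xi$ on $\M_{h,n}$, and satisfies
\[
R(c\xi)=c^{-1}R(\xi),\qquad R(\xi+a\xi^2)=R(\xi)+aF .
\]
\end{df}

\begin{lm}\label{lm:indep}
Let $h\ge2$, and suppose that pushing a marked point $y$ acts trivially on $U$. If $k\le h$, every $F\in\cF^k_{h,n}(U)$ is independent of $y$. If $k\le h-1$, so is every companion of $F$ at a point $z\ne y$.
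\end{lm}

\begin{proof}
Work on a fiber $C$ of the map forgetting $y$. Put $D=0$ in the case of $F$, and $D=z$ in the case of a companion, with $\xi$ fixed on $C$. We have a $k$-form along $C$ with poles bounded by $D$. Indeed, on the component that appears when $y$ meets $z$, a local coordinate at $z$ is $\xi/\xi(y)$.

Since $H^0(\omega_C(D))=H^0(\omega_C)$, the relative part $\psi(y;x_2,\dots,x_k)$ of this form is a holomorphic differential in $y$. It is killed by the connecting homomorphism, which is given by the Kodaira-Spencer class. By Serre duality,
\[
\sum_a(-1)^a\beta(x_a)\,\psi(x_a;x_1,\dots,\widehat{x_a},\dots,x_k)=0\qquad\text{for all }\beta\in H^0(\omega_C(-D)).
\]
For general points choose $\beta$ vanishing at $x_2,\dots,x_k$ but not at $x_1$. This gives $\psi=0$. What remains is constant in $y$, because $H^0(\mathcal O_C(D))=\nc$.
\end{proof}

\begin{lm}\label{lm:first}
Consider a stratum with two components, called inner and outer, and a node between them with inner branch $z$ and outer branch $w$. Let $U_1$ be an irreducible local system on the inner factor, such that no nonzero $U_1$-valued $k$-form has a companion at $z$. For any form $\phi$, the part $\phi_0$ of its restriction which has inner degree $k$ and inner isotypic type $U_1$ is independent of $w$.
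\end{lm}

\begin{proof}
First restrict along any other nodes, and take the part of $\phi$ invariant under the twist at the given node. Local coordinates $\xi,\eta$ at $z,w$ determine, through the plumbing $\xi\eta=q$, a tangent vector $\nu(\xi,\eta)=\partial_q$ transverse to the stratum. It depends only on the $2$-jets, and $\nu(c\xi,\eta)=c^{-1}\nu(\xi,\eta)$. Replacing $\xi$ by $\xi/(1-a\xi)$ turns the plumbing relation into $\eta+aq=q/\xi$. Hence
\[
\nu(\xi+a\xi^2,\eta)=\nu(\xi,\eta)-a\,\partial_w .
\]
Contract $\phi$ with $\nu$. Fix the outer curve and $\eta$, evaluate on outer tangent vectors until inner degree $k$ is left, and apply an equivariant map to $U_1$. The result is a companion of the form obtained in the same way from $-\iota_{\partial_w}\phi_0$. So $\iota_{\partial_w}\phi_0=0$. Since $\phi_0$ is closed, it is independent of $w$.
\end{proof}

\subsection{The equation of a tail}

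Call the two branches $z_+,z_-$ of a nonseparating node its \emph{feet}. Let $f$ be a form or a companion, written as a function of the points $x_a$. We say that $f$ \emph{splits} if its restriction to $\Delta_0$ is $f_++f_-$, with $f_+$ independent of $z_-$ and $f_-$ independent of $z_+$. This property is inherited when tails are split off.

Let $f_0$ be the restriction of $f$ to curves with a tail attached at a point $t$. If $f$ splits, then making the tail nodal shows that $f_0$ is $f_++f_-$ evaluated at $z_+=z_-=t$. Let $u$ be a local coordinate centered at $t$. Let $S$ denote the derivative along the Schiffer variation which replaces $u$ by $u+s/u$ and keeps all data away from $t$ fixed.

\begin{lm}\label{lm:cardy}
If $f$ splits, then $3\,\partial_t^2f_0+2\,Sf_0=0$.
\end{lm}

\begin{proof}
Attach an elliptic curve with flat coordinate $y$ by the plumbing $uy=\epsilon$. Project $f$ to the invariants of the mapping class group of the tail and expand in $\epsilon$. The coefficient of $\epsilon^k$ is a modular form of weight $k$ for $SL_2(\nz)$, holomorphic at the cusp. Therefore the coefficient of $\epsilon^2$ vanishes.

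At the cusp, $\frac12\coth(y/2)$ is a global coordinate on the normalization of the tail, with the feet at $\pm\frac12$. Moreover
\[
\frac\epsilon2\coth\frac y2=u+\frac{\epsilon^2}{12u}+O(\epsilon^4).
\]
So, to this order, the normalized curve is the Schiffer variation with $s=\epsilon^2/12$, with the feet at $\pm\epsilon/2$. The coefficient of $\epsilon^2$ is $\frac18\partial_t^2f_0+\frac1{12}Sf_0$.
\end{proof}

Let some of the other points, with coordinates $u_i$, approach $t$. Give each a weight $d_i$. The weight is $2$ for a point $x_a$, it is $1$ for the point $z$ of a companion, and it is $0$ for any other marked point. The part of $3\partial_t^2+2S$ that lowers the homogeneous degree in the $u_i$ by two is
\begin{equation}\label{eq:lead}
\mathcal D=3\Big(\sum_i\partial_i\Big)^2+2\sum_i\Big(\frac{\partial_i}{u_i}-\frac{d_i}{u_i^2}\Big).
\end{equation}
The remaining terms lower it by less. Thus for a form, $\mathcal D$ kills the leading homogeneous term of $f_0$. For a companion of $F$ the equation has one more term, a nonzero multiple of $u^{-3}F_0$, where $u$ is the coordinate of $z$. It comes from the variation of the $2$-jet at $z$.

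For one point of weight $d$, the indicial polynomial is $3e^2-e-2d$. Its roots are
\begin{equation}\label{eq:roots}
0,\ \tfrac13\quad(d=0),\qquad -\tfrac23,\ 1\quad(d=1),\qquad -1,\ \tfrac43\quad(d=2).
\end{equation}

\begin{prop}\label{pr:two}
Let $g\ge5$, $1\le p<g-2$ and $\phi\in\cF^p_g(U)$. In no nonzero restriction of $\phi$ does a connected subcurve of genus at least two carry degree zero.
\end{prop}

\begin{proof}
A nonzero constant on $\MM_{2,1}$ has no companion, since a companion would give a holomorphic affine connection on a curve of genus two. By Lemma~\ref{lm:indep}, the same holds on $\MM_{2,2}$.

Suppose that the proposition fails. After degenerating the subcurve, we find a nonzero restriction $1\otimes\phi'$ to $\M_{2,1}\times\M_{g-2,1}$. By Lemma~\ref{lm:first}, $\phi'$ is pulled back from $\M_{g-2}$. By Lemma~\ref{lm:bdry}(3), its restriction to $\Delta_0$ is nonzero.

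Put the genus two curve at the node. This identifies $\phi'|_{\Delta_0}$ with the restriction of $\phi$ to $\M_{2,2}\times\M_{g-3,2}$ of inner degree zero. By Lemma~\ref{lm:first}, it is independent of both feet. So $\phi'$ splits, and $\phi'_0$ is nonzero and independent of $t$. Its leading exponent in $x_1-t$ is then $0$, contrary to \eqref{eq:roots}.
\end{proof}

\section{The $3$-Spin Local System}

\subsection{A recognition principle}

Let $g\ge4$ and let $U$ be a local system on $\MM_g$. For an oriented nonseparating curve $\gamma$, the group $\Gamma_{g-1,2}$ acts on the vectors fixed by $T_\gamma$. Let $U_\pm=U_\pm(\gamma)$ be the subspace of these vectors which are also fixed by all pushes of the foot $z_\mp$.

A \emph{handle} is a one-holed torus $H$ with two curves $\gamma,\delta$ meeting once. Its mapping class group $\Gamma(H)$ is generated by $T_\gamma$ and $T_\delta$. For $\lambda=\zeta^{\pm1}$, let $E_\lambda$ be the following representation of $\Gamma(H)$. It has an orthonormal basis $e_+,e_-,e_0$. The twists $T_\gamma$ and $T_\delta$ act as complex reflections, with eigenvalue $\lambda$ on $e_0$ and on $e_++e_-+e_0$ respectively. The invariants are spanned by $e_+-e_-$, their complement is irreducible, and the boundary twist $(T_\gamma T_\delta)^6$ acts trivially.

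\begin{prop}\label{pr:rec}
Suppose that $U$ is irreducible and contains a copy of $E_\lambda$ with $e_+\in U_+$, $e_-\in U_-$ and $e_-\perp U_+$. Then $U$ is determined up to isomorphism by $g$ and $\lambda$, and it has the following properties.
\begin{enumerate}
\item $U=E_\lambda^{\otimes g}$, where the groups of $g$ disjoint handles act on the separate factors.
\item The vectors fixed by $T_\gamma$ form the orthogonal sum $U_+\oplus U_-$.
\item Every separating twist acts by a scalar.
\item The pushes of one handle along the two curves of another generate the endomorphism algebra of the factor belonging to the latter.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Gamma'$ be the mapping class group of the complement of $H$. Let $M$ be the span of the $\Gamma'$-translates of the inclusion $E_\lambda\to U$. For $m,m'\in M$, the operator $m'^*m$ commutes with $\Gamma(H)$, and its matrix entry between $e_+$ and $e_-$ is zero. Hence it is a scalar. So $V=E_\lambda\otimes M$ embeds isometrically in $U$. It is invariant under $\Gamma(H)$ and $\Gamma'$.

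Let $a$ be a nonseparating curve outside $H$. Slide it across the foot $z_-$ to get a curve $b$, and then across $z_+$ to get a curve $a'$, in such a way that $a$, $a'$ and $\partial H$ bound a pair of pants. Then $b$ misses $\gamma$ and meets $\delta$ once. By the definition of $U_\pm$, we have $T_b=T_a$ on $U_+$ and $T_b=T_{a'}$ on $U_-$.

Let $m\in M$ be a joint eigenvector of $T_a$ and $T_{a'}$, with eigenvalues $\alpha$ and $\alpha'$. Since $T_b$ commutes with $T_\gamma$, the projection of $T_b(e_0\otimes m)$ to $V$ has the form $e_0\otimes m'$. By the braid relation, $T_bT_\delta(e_+\otimes m)$ is an eigenvector of $T_\delta$ with eigenvalue $\alpha$. So is its projection to $V$, which is one third of
\[
\alpha(\lambda+2)\,e_+\otimes m+\alpha'(\lambda-1)\,e_-\otimes m+(\lambda-1)\,e_0\otimes m'\ne0 .
\]
Thus $\alpha\in\{1,\lambda\}$, and by symmetry $\alpha'\in\{1,\lambda\}$. If $\alpha=\lambda$, the three coefficients are equal, so $\alpha'=1$ and $m'=m$. If $\alpha=1$, their sum is zero, so $m'=(1+\lambda-\alpha')m$. In all cases $\|m'\|=\|m\|$. Therefore $T_b$ preserves $V$, and its eigenvalues are as follows.
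\[
\begin{array}{c|ccc}
(\alpha,\alpha')&e_+\otimes m&e_-\otimes m&e_0\otimes m\\ \hline
(\lambda,1)&\lambda&1&1\\
(1,\lambda)&1&\lambda&1\\
(1,1)&1&1&\lambda
\end{array}
\]
The groups $\Gamma(H)$, $\Gamma'$ and the twist $T_b$ generate $\Gamma_g$, so $V=U$. Now $U_+=e_+\otimes M$, and $U_-=e_-\otimes M$ because $\dim U_-=\dim U_+$. This proves (2).

By conjugation, every oriented nonseparating curve $c$ decomposes $U$ into three orthogonal \emph{sectors} of equal dimension. They are $U_+(c)$, $U_-(c)$ and the $\lambda$-eigenspace of $T_c$. The sector projections of $\gamma$ and $\delta$ generate $\mathrm{End}(E_\lambda)\otimes1$.

Consider the sector of $a$ on which pushing the foot facing $H$ is trivial. There $T_a=T_{a'}=1$. Comparing dimensions, we see that the three sectors of $a$ are the three rows of the table. In particular their projections commute with $\mathrm{End}(E_\lambda)\otimes1$. Hence $g$ disjoint handles give commuting matrix algebras, and $U=E_\lambda^{\otimes g}\otimes M_0$.

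The table expresses $T_b$ through the sector projections of $\gamma$ and $a$. So all the Lickorish generators act on $E_\lambda^{\otimes g}$ alone, by matrices depending only on $\lambda$. This gives $M_0=\nc$, uniqueness, and (1). A separating twist commutes with the algebras of $g$ disjoint handles that miss its curve, which gives (3). The push $T_aT_{a'}^{-1}$ has distinct eigenvalues on the three sectors of $a$, which gives (4).
\end{proof}

The two values of $\lambda$ give complex conjugate representations. So the next definition specifies at most one local system.

\begin{df}\label{df:W}
We denote by $W_g$ the local system as in Proposition~\ref{pr:rec}, if there is one, whose monodromy at a node cutting off a subcurve of genus two is $\zeta$.
\end{df}

\subsection{Forms with values in $W_g$}

\begin{prop}\label{pr:forms}
Let $1\le p\le g-1$ and $0\ne\phi\in\cF^p_g(W_g)$. Then $g=3p+1$, the form $\phi$ is unique up to a scalar, and it restricts to a nonzero multiple of \eqref{eq:flag}.
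\end{prop}

\begin{proof}
By Proposition~\ref{pr:rec}(2) and Lemma~\ref{lm:indep}, $\phi$ splits into two orthogonal parts. So whenever a restriction of $\phi$ to curves with tails is nonzero on $\Delta_0$, one more tail can be split off. Split off as many as possible. We obtain a nonzero form $A$ on $\M_{h,n}$, with $h+n=g$ and tails at $t_1,\dots,t_n$, which vanishes on $\Delta_0$. By Lemma~\ref{lm:bdry}(3), $n\ge1$. We bound $p$ from both sides.

\emph{Lower bound.} Take a deepest stratum on which $A$ is nonzero. Its graph is a tree, which we root at $t_1$. To each subtree hanging from an edge or leg assign the number
\[
3(\text{degree})-3(\text{genus})-(\text{number of points }t_i\text{ on it}).
\]
We claim that this number is at least $-1$, with equality only if the root of the subtree is joined to some $t_i$ through trivalent rational vertices. Use induction and Lemma~\ref{lm:bdry}(1). A top vertex with $c$ children gives at least $3g_v-3+2c\ge0$ if it has genus $g_v\ge1$, and at least $2c-6\ge0$ if it is rational with $c\ge3$. At a trivalent rational vertex the two children cannot both give $-1$, because the monodromy around two tails has no invariants. This proves the claim. For the same reason the whole tree cannot give $-1$. Hence $3p\ge3h+n-1$.

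\emph{Upper bound.} Apply Lemma~\ref{lm:cardy} at $t=t_1$. By \eqref{eq:roots}, $A$ has a pole at $x_1=t$. Let $\psi(t;x_2,\dots,x_p)\ne0$ be its residue, which is a differential in $t$.

If $p\ge2$, put $u_a=x_a-t$ and write $A=(u_1-u_2)B/u_1u_2$, with $B$ holomorphic and symmetric in $u_1,u_2$. The operator \eqref{eq:lead} satisfies
\[
\mathcal D\Big(\frac1{u_2}-\frac1{u_1}\Big)=\frac{4}{u_1u_2^2}-\frac4{u_1^2u_2},\qquad
\mathcal D\Big(\frac{u_1}{u_2}-\frac{u_2}{u_1}\Big)=\frac6{u_1^2}-\frac6{u_2^2}.
\]
So $B$ has no terms of degree less than two. Thus $\psi$ vanishes to order at least two at $t=x_2,\dots,x_p$. At $t_2,\dots,t_n$ its order is at least $-2/3$.

On a fixed curve $\log\|\psi\|$ is subharmonic away from these points. Therefore
\[
2h-2\ \ge\ 2(p-1)-\tfrac23(n-1),
\]
that is, $3p\le3h+n-1$. Equality holds only if $\psi$ spans a flat line. By Proposition~\ref{pr:rec}(4), there is no flat line when $h\ge1$. The two bounds give $h=0$ and $3p=g-1$.

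Finally, as a function of each $t_i\in\mathbb P^1$, the form $A$ has $g-1$ zeros of order at least $1/3$ and at most $p$ simple poles. So
\[
A=P(x)\prod_{i<j}(t_i-t_j)^{1/3}\prod_{a,i}(x_a-t_i)^{-1},
\]
where $P$ is a polynomial of degree at most $g-4=3(p-1)$ in each $x_a$. The double zeros of $\psi$ show that $\prod_{a<b}(x_a-x_b)^3$ divides $P$. The vectors invariant under all $g$ handles form a line. This gives \eqref{eq:flag}. Since every nonzero form has a nonzero restriction of this kind, $\phi$ is unique up to a scalar.
\end{proof}

Let $W'$ be the sector $U_+\subset W_4$, regarded as a local system on $\MM_{3,1}$ with marked point $z=z_+$. By the proof of Proposition~\ref{pr:rec}, it is irreducible and isomorphic to the space of $\Gamma(H)$-invariants of $W_4$.

\begin{lm}\label{lm:nocomp}
No nonzero $W'$-valued $1$-form on $\M_{3,1}$ has a companion at $z$. The same holds on $\M_{3,2}$ for the pullback of $W'$.
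\end{lm}

\begin{proof}
Lemma~\ref{lm:indep} reduces the second statement to the first. Let $F\ne0$ have a companion $R$. The invariants in $W'$ of a nonseparating twist are the sum of two sectors. So $F$ and $R$ split, by Lemma~\ref{lm:indep} in genus two. Moreover $F_0\ne0$, by Lemma~\ref{lm:bdry}(3) and the orthogonality of the sectors.

Let $z$ approach the point $t$ carrying the tail. The monodromy is $\zeta$, so all exponents in $u=z-t$ lie in $\frac13+\nz$. By \eqref{eq:roots}, $F_0=u^{1/3}(a+O(u))$ with $a\ne0$. The leading exponent of $R_0$ cannot be less than $-2/3$, since it would then be an indicial root. Because $-2/3$ is a root, $R_0$ contributes nothing to the coefficient of $u^{-8/3}$ in its equation. That coefficient is thus a nonzero multiple of $a$, a contradiction.
\end{proof}

\section{Slices of Small Degree}

In this section $\phi$ is a form as in Theorem~\ref{thm:main}, so Proposition~\ref{pr:two} applies. All slices are slices of $\phi$ or of its pullback to $\M_{g,1}$.

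\subsection{A count on trees}

A slice has \emph{type} $(h,k)$ if it is a $k$-form on $\M_{h,1}$. Its marked point is its \emph{root}, and its \emph{weight} is $5k-2h$. A tail has weight $-2$.

A slice is \emph{open} at a marked point if, in some nonzero restriction, that point lies on a component of genus one and degree zero. Otherwise it is \emph{sealed} there. For a slice of type $(h,k)$ these words refer to the root. If it is open and is not a tail, then it has a nonzero restriction in which a trivalent rational vertex joins the root, a tail, and a piece of type $(h-1,k)$. By Proposition~\ref{pr:two}, two open pieces can never be joined directly or through rational components of degree zero.

A slice of type $(h,k)$ is \emph{indecomposable} if it vanishes on all compact type strata with the root on a trivalent rational vertex. A \emph{cluster} is a slice of type $(3,1)$ which is nonzero on the stratum of rational curves with three tails. It has weight $-1$.

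\begin{lm}\label{lm:tree}
Let $\alpha$ be a slice of type $(h,k)$ and weight $w$. Assume that all its slices of type $(6,2)$ are open.
\begin{enumerate}
\item If $\alpha$ is indecomposable and $w<0$, then $\alpha$ is a tail or a cluster.
\item We have $w\ge-3$. If $w\le-2$, then $\alpha$ is open. If $w=-3$, then $\alpha$ has a slice of type $(4,1)$.
\end{enumerate}
The assumption is not needed in \textup{(1)} for $h\le6$, or in \textup{(2)} for $h\le5$.
\end{lm}

\begin{proof}
We use induction on $h$. The proof of (1) uses (2) only in smaller genus.

(1) Take a deepest compact type stratum on which $\alpha$ is nonzero. Let $c$ be the number of subtrees attached to the root vertex; we call them its children.

Suppose that the root vertex has genus $g_v\ge1$. By Lemma~\ref{lm:bdry}(2) its degree is at least $g_v-1+c$, so $w\ge3g_v-5+2c$. This is nonnegative unless $(g_v,c)=(1,0)$, and then $w<0$ only for a tail.

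Otherwise the root vertex is rational and carries a form of top degree $c-2$. Among all nonzero compact type restrictions with such a root vertex, choose one with $c$ minimal. Since $\alpha$ is indecomposable, $c\ge3$. We claim that if two children have weight at most $-2$, then both are tails.

Both are open, by induction. Suppose that the first is not a tail. Replace it by a trivalent vertex carrying a tail $t$ and another piece $y$, and smooth the node between this vertex and the root vertex. Write $x$ for the root and $s$ for the second child. We get a form of degree $c-2$ on $\M_{0,c+2}$ with positive mass on the divisor where $t$ and $y$ meet. By \cite{Ke1}, the sum of the divisors separating $\{t,y\}$ from $\{s,x\}$ is homologous to the sum of those separating $\{t,s\}$ from $\{x,y\}$. So one of the latter has positive mass. It is not the divisor where only $t$ and $s$ meet, since both are open. Every other one has a root vertex with fewer than $c$ children. This contradicts minimality and proves the claim.

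If at most one child has weight at most $-2$, then $w\ge5(c-2)-3-(c-1)\ge0$. Otherwise every child is a tail or has weight at least $-1$. Then $w\ge3c-10$, and $w<0$ only for three tails. This proves (1).

(2) Split off trivalent vertices at the root, and at the roots of the resulting pieces, as long as the restriction stays nonzero. We arrive at a rational curve of degree zero with indecomposable pieces attached. These may be regrouped at will. Suppose that $a$ of them are tails and $b$ have type $(3,1)$. By (1), $w\ge-2a-b$, and by Proposition~\ref{pr:two}, $a\le1$. Any two pieces of type $(3,1)$ can be grouped into a piece of type $(6,2)$, which is open by assumption.

Hence if $a=1$, then $b\le1$ and $\alpha$ is open. If $a=0$, then $b\le3$, and $\alpha$ is open when $b\ge2$. If $w=-3$, then $(a,b)$ is $(1,1)$ or $(0,3)$. In either case a tail can be grouped with a piece of type $(3,1)$.
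\end{proof}

\begin{crl}\label{cr:tree}
\begin{enumerate}
\item A slice of weight at most $-4$ has a sealed slice of type $(6,2)$.
\item A sealed slice of type $(6,2)$ has a slice of type $(4,1)$, on a subcurve not containing the root. Every slice of weight at most $-3$ has a slice of type $(4,1)$.
\item A slice of type $(4,1)$ is pulled back from $\M_4$, and it is nonzero on the stratum of rational curves with four tails.
\end{enumerate}
\end{crl}

\begin{proof}
Part (1) is immediate from the lemma.

For (2), decompose a sealed slice of type $(6,2)$ as in the proof above. Here $a=0$ and $w=-2$, so there are two clusters. Degenerate one of them to three tails $t_1,t_2,t_3$, and call the other $y$. With the root $x$, we get a $1$-form on $\M_{0,5}$ with positive mass on $D_{xy}$. In the relation
\[
D_{xy}+D_{t_1t_2}\sim D_{xt_1}+D_{yt_2}
\]
the divisor $D_{xt_1}$ has mass zero, because the slice is sealed. So $D_{yt_2}$ has positive mass, and $y$ and $t_2$ form a piece of type $(4,1)$. The second statement follows from this and Lemma~\ref{lm:tree}(2).

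For (3), degenerate a fiber of $\M_{4,1}\to\M_4$ to two curves of genus two. While the root moves on one of them, the other has degree zero. So the fiber has mass zero, and the slice is independent of its root. Its decomposition has $a=b=1$, which gives four tails.
\end{proof}

\subsection{Splitting in genus four}

\begin{lm}\label{lm:split}
Let $\Phi$ be a slice of degree two on $\M_{6,n}$ which is sealed at a marked point $x$. Let $F$ be a slice of $\Phi$ of type $(4,1)$, on a subcurve without marked points, with coefficients in $U$. Regard $F$ as a form on $\M_4$. Then the values of $F|_{\Delta_0}$ lie in $U_++U_-$, and $F$ splits.
\end{lm}

\begin{proof}
Consider curves consisting of a component $(C,z,z')$ of genus three and a component $(C',y,y',x,\dots)$ of genus two, with $z$ glued to $y$ and $z'$ to $y'$. Let $\Theta$ be the restriction of $\Phi$ with degree one on each.

We first show that $\Phi$ has mass zero on the surface $C\times C'$ swept out by $z$ and $y$. Degenerate $C$ to a genus two curve $C_2$ and an elliptic curve $E_0$ containing $z'$. Degenerate $C'$ to elliptic curves $E_1$ and $E_2$ containing $y'$ and $x$ respectively. The surface breaks into four products. If $z$ moves on $E_0$, then $C_2$ has degree zero. If $y$ moves on $E_1$, then $E_2$ has degree zero and contains $x$. In the remaining case $E_0\cup E_1$ is connected, has genus two, and has degree zero. So all four masses vanish, and
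\begin{equation}\label{eq:zy}
\iota_{\partial_z}\iota_{\partial_y}\Theta=0,\qquad\text{and likewise}\qquad\iota_{\partial_{z'}}\iota_{\partial_{y'}}\Theta=0 .
\end{equation}

Write a scalar coefficient of $\Theta$ as $\sum F_i\otimes G_i$ on the product of Teichm\"uller spaces, with both families linearly independent. Let $A$ be the span of the $F_i$. Let $K,K'\subset A$ be the subspaces of forms independent of $z$ and of $z'$. We claim that $A=K+K'$.

Otherwise there is a nonzero functional $\ell$ on $A$ vanishing on both. By \eqref{eq:zy}, the nonzero form $\sum\ell(F_i)G_i$ is independent of $y$ and $y'$. So $\Theta$ stays nonzero when $y$, $y'$ and $x$ come together. This puts a piece of type $(4,1)$ on a trivalent vertex with $x$. Such a piece is open by Lemma~\ref{lm:tree}, whereas $\Phi$ is sealed at $x$. The claim follows.

Now bring $y$ and $y'$ together. This shows that the scalar coefficients of $F|_{\Delta_0}$ are sums of elements of spaces $A$ as above. Hence on each irreducible constituent of the span of its values, the pushes of one of the feet act trivially. This is the first assertion. The second follows from Lemma~\ref{lm:indep}.
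\end{proof}

\begin{prop}\label{pr:four}
In Lemma~\ref{lm:split}, the local system $U$ is $W_4$.
\end{prop}

\begin{proof}
Take disjoint handles $H,H_1,H_2,H_3$. Make $H_1,H_2,H_3$ into tails at points $t_1,t_2,t_3$. By Corollary~\ref{cr:tree}(3), the restriction of $F$ is a nonzero form on $\M_{1,3}$. Let $G\subset U$ be the span of its values. It contains a nonzero value $v$ of the restriction to four tails, and $v$ is fixed by the groups of all four handles.

Apply Lemma~\ref{lm:cardy} to each eigencomponent of the monodromy at $t_i=t_j$. Its leading exponent is $0$ or $1/3$. Exponent $0$ would give a subcurve of genus two and degree zero. So this monodromy is the scalar $\zeta$ on $G$.

Let $X$ and $Y$ be the pushes of $t_1$ along the curves $\gamma$ and $\delta$ of $H$. Their commutator is a loop around $t_2$ and $t_3$. It therefore acts on $G$ by a primitive cube root of unity. The group $\Gamma(H)$ normalizes the group generated by $X$, $Y$ and the scalars.

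The projections to $U_+$ and $U_-$ commute with each other and with $\Gamma_{3,2}$. By Lemma~\ref{lm:split}, $v=v_++v_-$, where $v_+$ is the projection of $v$ to $U_+$ and $v_-\in U_-$. Up to inversion, $X=T_\gamma T_{\gamma'}^{-1}$, where $\gamma'$ encloses $z_-$ and $H_1$ on one side, and $z_+$, $H_2$, $H_3$ on the other. On $v_+$ the twist $T_{\gamma'}$ equals the twist around $H_1$, so it is trivial. On $v_-$ it equals the twist around $H_2$ and $H_3$, so it is a primitive cube root of unity. Thus a scalar multiple $Z$ of $X$ satisfies $(1+Z+Z^2)v=0$. Conjugating by $\Gamma(H)$, we get a scalar multiple $Z'$ of $Y$ with $(1+Z'+Z'^2)v=0$.

The operators $Z^3$ and $Z'^3$ commute with $Z$ and $Z'$ and fix $v$. So $v$ lies in a multiple of the irreducible three dimensional representation of the Heisenberg group generated by $Z$ and $Z'$. In that representation the two equations define a line. Hence $v$ generates a single copy $E$, and $\Gamma(H)$ preserves $E$.

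Choose an orthonormal eigenbasis $e_+,e_-,e_0$ of $Z$ in $E$, with $Ze_0=e_0$, which $Z'$ permutes cyclically. Then $v$ is proportional to $e_+-e_-$. After relabeling, $v_\pm$ are nonzero multiples of $e_\pm$. The twist $T_\gamma$ fixes $e_\pm$ and multiplies $e_0$ by some $\lambda$. The commutator of $T_\gamma$ and $Z'$ is a scalar multiple of $Z^{\pm1}$, and its eigenvalues are $1,\lambda,\lambda^{-1}$. So $\lambda=\zeta^{\pm1}$. By conjugation, $T_\delta$ is the reflection with eigenvalue $\lambda$ on the fixed vector $e_++e_-+e_0$ of $Z'$.

Thus $E=E_\lambda$, with $e_\pm\in U_\pm$ and $e_-\perp U_+$. Proposition~\ref{pr:rec} applies, and the genus two monodromy was found to be $\zeta$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\textbf{Step 1: A movable subcurve of genus three.}
The pullback of $\phi$ to $\M_{g,1}$ has weight $5p-2g\le-4$. By Corollary~\ref{cr:tree} and Proposition~\ref{pr:four}, it has a slice of type $(4,1)$ with coefficients in $W_4$. Splitting off a tail gives a slice of $\phi$ of type $(3,1)$ with coefficients in $W'$, from which a further tail can be split off. Call its subcurve $B$.

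By Lemmas~\ref{lm:first} and~\ref{lm:nocomp}, the corresponding part of the restriction of $\phi$ to $\M_{3,1}\times\M_{g-3,1}$ does not depend on the point at which $B$ is attached.

\textbf{Step 2: A subcurve of genus four on which every slice splits.}
Split off the further tail from $B$. A slice on the outer factor has weight $5(p-1)-2(g-3)\le-3$. By Corollary~\ref{cr:tree}(2), it has a slice of type $(4,1)$ on a subcurve $R$. By Step~1 we may attach $B$ at the node which cuts off $R$.

We obtain a nonzero restriction of $\phi$ of the following shape. The subcurve $R$ has degree one and is attached to a component of genus two and degree one. That component also carries a tail and, if $g>7$, the rest of the curve. Together, $R$ and the genus two component have genus six and degree two. By Proposition~\ref{pr:two}, every slice on their union is sealed at the point carrying the tail.

Let $V\subset U$ be the span of the values of the entire restriction of $\phi$ of this shape, taken without any isotypic projection. By Proposition~\ref{pr:four}, the mapping class group of $R$ acts on $V$ through a multiple of $W_4$. Degenerating $R$ to four tails gives a nonzero value $v\in V$. By Proposition~\ref{pr:rec}(1), $v$ lies in a single copy of $W_4$. For one of the four handles $H\subset R$ we have, after scaling, $v=e_+-e_-$ in a copy of $E_\lambda$.

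\textbf{Step 3: Propagation.}
The vector $e_+$ is fixed by $T_\gamma$ and by all pushes of $z_-$ inside $R$, and $e_-$ is orthogonal to all vectors with this property. We show that $e_+$ is also fixed by pushes outside $R$.

The slices on $R$ are independent of their root. So we may pinch $\gamma$ and put the root at the resulting node. Hence $v$ lies in the span of the values of the restriction of $\phi$ to $\M_{3,2}\times\M_{g-4,2}$ of inner degree one. In this stratum $z_+$ is an inner point and $z_-$ is an outer point.

Project to the isotypic part of the inner group given by the pullback of $W'$, with $z=z_+$. The projection of $v$ is $e_+$. By Lemmas~\ref{lm:first} and~\ref{lm:nocomp}, the projected form is independent of $z_-$. So $e_+$ is fixed by pushes of $z_-$ on the outer component.

Loops inside and outside $R$ generate all pushes of $z_-$. Hence $e_+\in U_+$. By symmetry $e_-\in U_-$, and we have seen that $e_-\perp U_+$. Proposition~\ref{pr:rec} gives $U=W_g$, and Proposition~\ref{pr:forms} gives the remaining assertions. \qed

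\section{An Example: Finite Covers of $\MM_g$}

\begin{crl}
Let $\Gamma\subset\Gamma_g$ be any subgroup of finite index, and let $Y$ be a smooth projective model of the corresponding cover of $\MM_g$. For $1\le p\le(2g-4)/5$ we have $h^{p,0}(Y)=0$ unless $g=3p+1$. In that case $h^{p,0}(Y)\le3^g$.
\end{crl}

\begin{proof}
Near the boundary, the cover is dominated by smooth charts obtained by taking roots of the smoothing parameters. A holomorphic form on $Y$ pulls back to a holomorphic form on these charts. So it defines an element of $\cF^p_g(\nc[\Gamma_g/\Gamma])$. By Theorem~\ref{thm:main}, the dimension of this space is zero unless $g=3p+1$, and is then at most the multiplicity of $W_g$ in $\nc[\Gamma_g/\Gamma]$. That multiplicity is at most $\dim W_g=3^g$.
\end{proof}

For instance, every finite cover of $\MM_{100}$ has $h^{p,0}=0$ for $1\le p\le39$, with the single possible exception $p=33$. For covers of $\MM_{101}$ the same range has no exception.

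\begin{thebibliography}{99}

\bibitem{BPZ} A.\,Belavin, A.\,Polyakov, A.\,Zamolodchikov, \emph{Infinite conformal symmetry in two-dimensional quantum field theory}, Nuclear Phys.\ B \textbf{241} (1984), 333--380.

\bibitem{BFK} W.\,Boucher, D.\,Friedan, A.\,Kent, \emph{Determinant formulae and unitarity for the $N=2$ superconformal algebras in two dimensions or exact results on string compactification}, Phys.\ Lett.\ B \textbf{172} (1986), 316--322.

\bibitem{Ca} J.\,Cardy, \emph{Critical percolation in finite geometries}, J.\ Phys.\ A \textbf{25} (1992), L201--L206.

\bibitem{EH} M.\,Ershov, S.\,He, \emph{On finiteness properties of the Johnson filtrations}, Duke Math.\ J.\ \textbf{167} (2018), 1713--1759.

\bibitem{GKR} S.\,Galatius, A.\,Kupers, O.\,Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ.\ Math.\ IH\'ES \textbf{130} (2019), 1--61.

\bibitem{Hain} R.\,Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, Current Topics in Complex Algebraic Geometry, MSRI Publ.\ \textbf{28} (1995), 97--143.

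\bibitem{Ha} J.\,Harer, \emph{The virtual cohomological dimension of the mapping class group of an orientable surface}, Invent.\ Math.\ \textbf{84} (1986), 157--176.

\bibitem{JKV1} T.\,Jarvis, T.\,Kimura, A.\,Vaintrob, \emph{Moduli spaces of higher spin curves and integrable hierarchies}, Compositio Math.\ \textbf{126} (2001), 157--212.

\bibitem{JKV} T.\,Jarvis, T.\,Kimura, A.\,Vaintrob, \emph{Stable spin maps, Gromov-Witten invariants, and quantum cohomology}, \texttt{math.AG/0012210}.

\bibitem{Ke1} S.\,Keel, \emph{Intersection theory of moduli space of stable $n$-pointed curves of genus zero}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{330} (1992), 545--574.

\bibitem{Ke2} S.\,Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann.\ of Math.\ \textbf{149} (1999), 253--286.

\bibitem{Lo} E.\,Looijenga, \emph{Connectivity of complexes of separating curves}, Groups Geom.\ Dyn.\ \textbf{7} (2013), 443--450.

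\bibitem{Pu} A.\,Putman, \emph{The stable cohomology of the moduli space of curves with level structures}, preprint, 2022.

\bibitem{PW} A.\,Putman, B.\,Wieland, \emph{Abelian quotients of subgroups of the mapping class group and higher Prym representations}, J.\ London Math.\ Soc.\ \textbf{88} (2013), 79--96.

\bibitem{Ti} K.\,Timmerscheidt, \emph{Mixed Hodge theory for unitary local systems}, J.\ Reine Angew.\ Math.\ \textbf{379} (1987), 152--171.

\bibitem{We} R.\,Weissauer, \emph{Vektorwertige Siegelsche Modulformen kleinen Gewichtes}, J.\ Reine Angew.\ Math.\ \textbf{343} (1983), 184--202.

\bibitem{W} E.\,Witten, \emph{Algebraic geometry associated with matrix models of two dimensional gravity}, Topological Methods in Modern Mathematics, Publish or Perish, Houston, 1993, 235--269.

\end{thebibliography}
\end{document}
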